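# Uniform bounds for Picard lattices and Brauer groups of K3 surfaces over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the complex function field analogues of two conjectures on K3 surfaces: Shafarevich's on Néron–Severi lattices and Várilly-Alvarado's on Brauer groups. The bounds hold in every Picard rank and depend only on the gonality of the base curve. We also obtain the analogue of Coleman's conjecture for abelian surfaces. Finally, on orthogonal modular varieties of large discriminant, every rational or elliptic curve lies in a special divisor.

## 1. Introduction

Over number fields of bounded degree there are three related conjectures (see [OSZ]).

- Shafarevich [Sh]: only finitely many lattices occur as $\mathrm{NS}(\bar X)$ for a K3 surface $X$.
- Várilly-Alvarado [VA], in the strong form of [OSZ]: the Brauer group of a K3 surface, modulo constants, has bounded order.
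- Coleman: only finitely many rings occur as $\mathrm{End}(\bar A)$ for abelian varieties of a given dimension.

In the geometric analogue the field is $K=\mathbb C(B)$, for a smooth projective curve $B$. The degree is replaced by the gonality of $B$, and isotrivial varieties must be excluded.

**Theorem A.** *There is an absolute constant $C$ such that, for every $B$ of gonality $d$ and every non-isotrivial K3 surface $X/K$,*
$$|\operatorname{disc}\mathrm{NS}(\bar X)|,\qquad |\mathrm{Br}(\bar X)^{\mathrm{Gal}(\bar K/K)}|,\qquad |\mathrm{Br}(X)|$$
*are at most $\exp(Cd^4)$. In particular, for each $d$ only finitely many lattices $\mathrm{NS}(\bar X)$ occur.*

*The first two bounds also hold for non-isotrivial abelian surfaces. They hold for non-isotrivial projective hyperkähler varieties if $\mathrm{Br}(\bar X)$ is replaced by its divisible part and $C$ may depend on the Beauville–Bogomolov lattice.*

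This follows from a statement in Hodge theory. Let $L$ be an even lattice of signature $(r-2,2)$, with $r\ge3$. Put $\Delta=[L^\vee:L]$ and
$$D_L=\{[\omega]\in\mathbb P(L_{\mathbb C}):(\omega,\omega)=0,\ (\omega,\bar\omega)<0\}.$$
An *$L$-variation* on a Zariski open set $U\subset B$ is a representation $\pi_1(U)\to O(L)$ with a nonconstant equivariant holomorphic map $[\omega]:\tilde U\to D_L$. A real vector $v$ is *Hodge* at $z$ if $(v,\omega(z))=0$. The variation is *generic* if no nonzero $v\in L$ is Hodge everywhere. It is *stable* if the monodromy acts trivially on $L^\vee/L$.

**Theorem B.** *Suppose $U\subset B$ carries a generic stable $L$-variation, where $B$ has genus $g$ and gonality $d$.*

1. *We have $\log\Delta\le C(r)\,d^4$.*
2. *If some local monodromy is nontrivial, which is automatic for $g\le1$, then $\Delta\le\big(3^{r+6}(g+1)^2\big)^r$.*

**Corollary C.** *For each $d$, only finitely many rings occur as $\mathrm{End}(\bar A)$, where $B$ has gonality at most $d$ and $A/\mathbb C(B)$ is an abelian surface such that $\bar A$ has no isotrivial factor.*

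**Corollary D.** *Let $\Gamma\subset O(L)$ have finite index and act trivially on $L^\vee/L$. An irreducible curve in $\Gamma\backslash D_L$ that lies in no special divisor has gonality at least $c(r)(\log\Delta)^{1/4}$, with $c(r)>0$. If $\Delta>(4\cdot3^{r+6})^r$, it has geometric genus at least $2$.*

Here a special divisor is the image of $v^\perp$ for some $0\ne v\in L$. For example, on the moduli space of polarized K3 surfaces of degree greater than $(4\cdot3^{27})^{21}$, every rational or elliptic curve lies in a Noether–Lefschetz divisor. The Hilbert modular surface of a real quadratic field of discriminant $D$ has $r=4$ and $\Delta=D$ [Br]. So for $D>10^{22}$, all its rational and elliptic curves are components of Hirzebruch–Zagier curves.

### Previous results

The geometric results I know of concern special families or other uniformity questions.

- In Picard rank 19 the moduli spaces are Shimura curves, and Abramovich's gonality bound [Ab] applies. Bragg, Brakkee and Várilly-Alvarado [BBV] prove gonality growth there for Brauer classes of order $\ell^m$, with the lattice and the prime $\ell$ fixed.
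- Bakker and Tsimerman proved the geometric Frey–Mazur conjecture, first for fake elliptic curves in terms of the genus [BT1], then for elliptic curves in terms of the gonality [BT2]. In the present language, [BT2] concerns Brauer classes of prime order on Kummer surfaces of products of elliptic curves.
- Li [Li] shows that curves of bounded genus are special, or absent, on certain compact Shimura surfaces of large discriminant.
- Strong hyperbolicity holds at high full level [Bru]. Moduli spaces of K3 surfaces of large degree are of general type [GHS], and almost all Hilbert modular varieties satisfy the Green–Griffiths conjecture [RT]. The last two results do not identify the curves of low genus.
- Looper and Yap [LY] proved the geometric torsion conjecture for abelian varieties; see also [GG].

Over number fields, the CM case [OS] and $\ell$-primary bounds in a fixed one-parameter family [CC] are known. The present paper does not settle the number field conjectures.

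### Method

We use the idea of [BT1]. A curve of low genus must meet the ramification locus of the moduli space at a rate comparable to its volume. Volume–multiplicity inequalities and an arithmetic repulsion principle forbid this unless the curve is special.

In [BT1] the inequalities are local ones, due to Hwang and To. We replace them by one global inequality (§3), obtained by applying Poisson summation to Kudla's Green function [Ku] and the Kudla–Millson form [KM]. García [Ga] studies the boundary behaviour of that form in detail; here positivity suffices. This proves Theorem B(2) in §4.

For the gonality bound, Weil restriction to $\mathbb P^1$ is unavailable because it destroys the condition $h^{2,0}=1$. Instead we combine a repulsion statement for short dual vectors (§6) with a planar separator argument (§7).

## 2. Preliminaries

Fix a generic stable $L$-variation, and put
$$V=L_{\mathbb R},\qquad a=\Delta^{-1/r}.$$
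We use two standard facts [Sc]. The period map extends across punctures with trivial monodromy. Every local monodromy has a power of the form $\exp N$ with $N^3=0$.

We may therefore assume that $U=B\setminus S$ and that each $s\in S$ has nontrivial monodromy. The components of $D_L$ are bounded domains, so $U$ is hyperbolic. Give it the complete metric of curvature $-1$, with area form $dA$. Write $dd^c=\frac i{2\pi}\partial\bar\partial$.

### Hodge norms

Choose a holomorphic lift $\omega$ on $\tilde U$. Put $\|\omega\|^2=-(\omega,\bar\omega)$ and $\sigma_v=(v,\omega)$. Let $P_z$ be the negative plane spanned by the real and imaginary parts of $\omega(z)$. Write $v=v_++v_-$ with $v_-\in P_z$ and $v_+\perp P_z$. Define
$$R_v=-(v_-,v_-)=2|\sigma_v|^2/\|\omega\|^2,\qquad |v|^2=(v,v)+2R_v .$$
The Hodge norm $|\cdot|=|\cdot|_z$ is Euclidean, and $|(v,w)|\le|v||w|$. Put
$$\Omega=-dd^c\log\|\omega\|^2,\qquad h=\int_U\Omega .$$

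In a local coordinate $t$, let $\eta=\partial_t\omega-(\partial_t\log\|\omega\|^2)\,\omega$. This vector lies in $P_z^\perp\otimes\mathbb C$. Write $\eta=|\eta|\hat\eta$ with $\hat\eta$ a unit vector of that space, and put $\kappa=|\eta|^2/\|\omega\|^2$. Differentiation gives, when $\sigma_v\not\equiv0$,
$$\Omega=\kappa\,\tfrac i{2\pi}dt\wedge d\bar t,\qquad |\partial_tR_v|^2=2\kappa R_v|(v,\hat\eta)|^2,\qquad dd^c\log R_v=\Omega+[\operatorname{div}\sigma_v].\tag{1}$$

The metric $2\kappa|dt|^2$ is pulled back from the invariant metric on $D_L$ with holomorphic sectional curvature at most $-1$. The Ahlfors–Schwarz lemma gives $\Omega\le dA/2\pi$. Hence
$$0<h\le 2g-2+|S|.\tag{2}$$
Together with (1), it also gives $|\nabla R_v|\le2|v_+||v_-|$. Thus
$$|\nabla\log|v||\le1,\qquad |\nabla\log R_v|\le2|v_+|/|v_-|.\tag{3}$$
In particular a deck transformation $\gamma$ has operator norm $\|\gamma\|_z\le e^{\operatorname{dist}(z,\gamma z)}$. These gradient bounds remain valid if we delete more points from $U$.

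### Green's formula

**Lemma 1.** *Let $\Sigma\subset B$ be finite. Let $\varphi$ be locally integrable on $B\setminus\Sigma$, with $dd^c\varphi=\alpha-\beta$, where $\alpha,\beta$ are positive measures and $\alpha$ is finite. For $s\in\Sigma$ with local coordinate $t$, the limit*
$$k_s(\varphi)=\lim_{\epsilon\to0}\frac{\text{mean of }\varphi\text{ on }|t|=\epsilon}{\log\epsilon^{-2}}$$
*exists in $[-\infty,\infty)$, and $\int\alpha-\int\beta=\sum_sk_s(\varphi)$.*

*Proof.* Differentiate the mean with respect to $\log\epsilon^{-2}$. By Green's formula, the change of this derivative between two radii is the $(\alpha-\beta)$-mass of the annulus. The sum of the derivatives over $s$ is the mass outside the discs. Let $\epsilon\to0$. ∎

A function that is Lipschitz for the hyperbolic metric is $O(\log\log|t|^{-1})$ at a puncture, so it contributes nothing to $k_s$.

### Covolumes

In any Hodge norm, $L$ has covolume $\Delta^{1/2}$. Its Euclidean dual is the image of $L^\vee$ under the isometry $v\mapsto v_+-v_-$. So for a primitive sublattice $M\subset L$,
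$$\operatorname{covol}(L^\vee\cap M^\perp)=a^{r/2}\operatorname{covol}(M).\tag{4}$$
For any Euclidean lattice $M$ of rank $k$ and any $c>0$, Poisson summation gives
$$\sum_{v\in M}e^{-\pi c|v|^2}\ge c^{-k/2}/\operatorname{covol}(M).\tag{5}$$

**Lemma 2.** *Let $\gamma\in O(L)$ act trivially on $L^\vee/L$, and let $A$ be $\gamma-1$ or $\gamma-\gamma^{-1}$. Let $M=L\cap A(V)$ have rank $k\ge1$. Then $\operatorname{covol}(M)^2\le\|A\|^k$ in every Hodge norm.*

*Proof.* We have $\ker A=M^\perp$ and $AL^\vee\subset L$. Thus $A$ embeds $L^\vee/(L^\vee\cap M^\perp)$ in $M$ with finite index. By (4), this quotient has covolume $1/\operatorname{covol}(M)$. Therefore $\operatorname{covol}(M)\le\|A\|^k/\operatorname{covol}(M)$. ∎

## 3. A global volume–multiplicity inequality

Kudla's Green function is
$$\xi_v=e^{-\pi(v,v)}\int_1^\infty e^{-2\pi uR_v}\frac{du}u .$$
For an absolute constant $C$ it satisfies
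$$(\log2)\,e^{-3\pi|v|^2}\le\xi_v\le Ce^{-\pi|v|^2}\big(1+\log^+(1/R_v)\big).\tag{6}$$
The lattices $\mathcal L=a^{1/2}L$ and $\mathcal L^\vee=a^{-1/2}L^\vee$ have covolume one. Write $\sum'$ for the sum over the disjoint union of $\mathcal L\setminus0$ and $\mathcal L^\vee\setminus0$. Define
$$F=\sum\nolimits'\xi_v\ \ge 0,\qquad \nu=\sum\nolimits' e^{-\pi(v,v)}[\operatorname{div}\sigma_v].$$
Both descend to $U$.

**Proposition 3.** *The function $F$ is locally integrable and $dd^cF=2\Omega-\nu$. Consequently*
$$\nu(U)+\sum_{s\in S}k_s(F)=2h,\qquad k_s(F)\ge0.\tag{7}$$

*Proof. Convergence.* We must show that no $\sigma_v$ is extremely small. Let $V_b\subset V_{\mathbb C}$ be the space of vectors with bounded monodromy orbit. It is the sum of the irreducible subrepresentations with bounded image. It is therefore a sum of isotypic components of the socle, and so is defined over $\bar{\mathbb Q}$. It contains $V_0=\{v\in V:\sigma_v\equiv0\}$, because $V_0$ is invariant and positive definite.

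We claim $V_b\cap L=0$. A nonzero vector in this intersection has a finite orbit $O$. By genericity, $\varphi=-\sum_{w\in O}\log R_w$ is a locally integrable function on $U$. By (1), $dd^c\varphi\le-\Omega$. By (3) and $R_w\le|w|^2$, each $k_s(\varphi)\ge0$. This contradicts Lemma 1.

Liouville's inequality now gives $\operatorname{dist}(v,V_0)\ge c|v|^{-n}$ for $0\ne v\in L^\vee$, in a fixed Hodge norm and for some $c,n>0$. On a closed coordinate disc, $\sup|\sigma_v|$ is a norm on $V/V_0$. By compactness, $\int\big|\log|\sigma_v|\big|$ is bounded on the unit sphere of this norm. So the integral of $\log^+(1/R_v)$ over the disc is $O(\log(2+|v|))$ for $v$ in either lattice. By (6), the series for $F$ converges in $L^1_{\rm loc}$.

*The equation.* From (1) and the chain rule,
$$dd^c\xi_v=\psi(v)\,\Omega-e^{-\pi(v,v)}[\operatorname{div}\sigma_v],\qquad \psi(v)=\big(4\pi|(v,\hat\eta)|^2-1\big)e^{-\pi|v|^2}.$$
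The Fourier transform of $(4\pi x^2-1)e^{-\pi x^2}$ is its negative. Splitting $\hat\eta$ into real and imaginary parts shows that $\hat\psi=-\psi$, with respect to the Hodge norm. Also $\psi$ is invariant under $v\mapsto v_+-v_-$. Poisson summation gives
$$\sum_{\mathcal L}\psi+\sum_{\mathcal L^\vee}\psi=0.$$
Since $\psi(0)=-1$, we get $\sum'\psi(v)=2$. This proves the equation, and (7) follows from Lemma 1 and $F\ge0$. ∎

Call a point of $U$ *special* if some $0\ne w\in L^\vee$ with $(w,w)\le a$ is Hodge there. The vectors $\pm a^{-1/2}w$ give such a point $\nu$-mass at least $2e^{-\pi}$. Hence
$$\#\{\text{special points}\}\le e^\pi h.\tag{8}$$

## 4. Punctures, and the proof of Theorem B(2)

**Proposition 4.** *Put $x=1/a$ and assume $x\ge18$. For every $s\in S$,*
$$k_s(F)\ge\min\Big\{\sqrt{x/18},\ \frac{x}{330\cdot3^r}\Big\}.$$

*Proof.* Let $\gamma$ be the local monodromy. We use that a quasi-unipotent integer matrix congruent to $1$ modulo $3$ is unipotent, and that elements of $\mathrm{GL}_k(\mathbb F_3)$ have order at most $3^k-1$.

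*Suppose $\gamma$ has finite order $n$.* Let $M=L\cap(\gamma-1)V$, of rank $k\ge1$. The group generated by $\gamma$ acts faithfully on $M$, so $n\le3^k-1$. In the coordinate $t^{1/n}$ the period map extends, with a value $[\omega_0]$ fixed by $\gamma$. In the Hodge norm at that point $\|\gamma-1\|\le2$. Lemma 2 gives $\operatorname{covol}(M)\le2^{k/2}$.

If $\gamma\omega_0=\omega_0$, the lattice $a^{1/2}M\subset\mathcal L$ is Hodge at $\omega_0$. Otherwise $\omega_0\in M_{\mathbb C}$, and $\mathcal L^\vee\cap M^\perp$ is Hodge there. By (4), the lattice in question has covolume $a^{k/2}\operatorname{covol}(M)$ in both cases.

For each of its nonzero vectors, $R_v=O(|t|^{2/n})$, so
$$\xi_v\ge \tfrac1n e^{-\pi(v,v)}\log|t|^{-2}-O(1).$$
Summing over arbitrarily large finite sets of these vectors and using (5),
$$k_s(F)\ge\frac{(x/2)^{k/2}-1}{3^k-1}\ge(x/18)^{k/2}\ge\sqrt{x/18}.$$

*Suppose $\gamma$ has infinite order.* Choose $n<3^r$ with $\gamma^n=\exp N$ unipotent, and put $A=\gamma^n-\gamma^{-n}=2N$. This operator is nonzero and skew, so its rank $k$ is at least $2$.

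Take $t$ with $\{0<|t|<1\}\subset U$, and put $y=\frac1{4\pi}\log|t|^{-2}$. The circle through $t$ has hyperbolic length at most $1/y$, so $\|\gamma^{\pm jn}\|\le e^{jn/y}$. Use $jA=\gamma^{jn}-\gamma^{-jn}$ with $j=\lfloor y/n\rfloor$. This gives $\|A\|\le6n/y$ for large $y$.

Keep only the terms of $F$ with $v\in\mathcal L\cap A(V)$. By (6), (5) and Lemma 2, for large $y$,
$$F\ge(\log2)\big((3a\|A\|)^{-k/2}-1\big)\ge(\log2)\Big(\frac{xy}{18n}-1\Big).$$
Hence $k_s(F)\ge x\log2/(72\pi n)\ge x/(330\cdot3^r)$. ∎

*Proof of Theorem B(2).* Assume $S\neq\emptyset$; by (2) this holds if $g\le1$. By (7) and (2),
$$\sum_sk_s(F)\le4g-4+2|S|\le\max(2,4g-2)\,|S|.$$
If $x>3^{r+6}(g+1)^2$, Proposition 4 makes every summand larger than $\max(2,4g-2)$. This is a contradiction. ∎

## 5. Controlling the genus

From now on $C_r$ denotes positive constants that depend only on $r$.

**Lemma 5.** *To prove Theorem B(1), we may assume $g\le C_r\,d\,h$.*

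*Proof.* The lattice $L$ embeds primitively in the even unimodular lattice $\Lambda$ of signature $(8r+2,2)$ [Ni, Theorem 1.12.4]. By stability, the monodromy extends to $\Lambda$ by the identity on $L^\perp$.

Let $D^+$ be the component of $D_\Lambda$ containing the periods. Let $\Gamma\subset O(\Lambda)$ consist of the elements that preserve $D^+$ and are trivial modulo $3$. It acts freely on $D^+$. Put $Y=\Gamma\backslash D^+$. By Baily–Borel [BB], there is $k=k(r)$ such that the cusp forms of weight $k$ embed $Y$ in a projective space.

A cover of $U$ of degree at most $C_r$ maps to $Y$, and this map is algebraic [Bo]. Let $U'$ be the normalization of the closure of its image. Its gonality is at most $C_rd$, since gonality does not increase on passing to a dominated curve.

Over $U'$, the vectors of $\Lambda$ that are Hodge everywhere form exactly $L^\perp$. So the monodromy of $U'$ preserves $L^\perp$ and $L$. It is trivial on $L^\perp$, because that lattice is definite and the action is trivial modulo $3$. As $\Lambda$ projects onto $L^\vee$, it is trivial on $L^\vee/L$. Thus $U'$ carries a generic stable $L$-variation. Replace $U$ by $U'$, and let $B,g,d,h$ refer to the new curve.

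A cusp form $f$ has bounded Petersson norm. If $f$ does not vanish identically on $U$, Lemma 1 applied to $-\log\|f\|^2$ shows that it has at most $kh$ zeros there. Hence ratios of weight $k$ cusp forms have degree at most $kh$ on $B$.

These ratios generate $\mathbb C(B)$. So a general one generates $\mathbb C(B)$ together with a given function of degree $d$. By Castelnuovo's inequality, a function field generated by functions of degrees $d$ and $d'$ has genus at most $dd'$. Therefore $g\le kdh$. ∎

Assume the conclusion of Lemma 5. We may also assume $1/a\ge330\cdot3^r$. Then (7) and Proposition 4 give $|S|\le2h$.

Let $U^\circ$ be $U$ with its special points removed. In §§6–7 all metric notions refer to the complete hyperbolic metric of $U^\circ$. By (8) and Gauss–Bonnet,
$$\operatorname{area}(U^\circ)\le C_r\,d\,h.\tag{9}$$

## 6. Repulsion

For a parameter $Q\ge2$, put
$$\tau=\frac a{12Q^4},\qquad \mathcal W=\{w\in L^\vee\setminus0:(w,w)\le\tau\}.$$
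For $w\in\mathcal W$, the function $\sigma_w$ has no zero on $\tilde U^\circ$.

**Lemma 6.** *There is an absolute constant $C_0\ge6$ such that, for $w,w'\in\mathcal W$, we have $|\nabla\log(R_w/R_{w'})|\le C_0$ at every point where $Q^{-2}\le R_w/R_{w'}\le Q^2$.*

*Proof.* If $R_w\ge\tau$, then $|w_+|^2=(w,w)+R_w\le2R_w$. So by (3),
$$R_w\ge\tau\ \Longrightarrow\ |\nabla\log R_w|\le3.\tag{10}$$
This settles the case where $R_w$ and $R_{w'}$ are both at least $\tau$.

Otherwise both are at most $Q^2\tau$ at the given point $z$, and so $|w|^2,|w'|^2\le3Q^2\tau$. We may assume that $w,w'$ are independent. For integers $|p|,|q|\le Q$, not both zero, the vector $v=pw+qw'$ satisfies $(v,v)\le12Q^4\tau=a$. Hence $\sigma_v$ has no zero on all of $\tilde U^\circ$.

Choose $j\in\mathbb Z$ with $2^{|j|}\le Q$ such that $\phi=2^{-j}\sigma_w/\sigma_{w'}$ satisfies $\frac12\le|\phi(z)|\le2$. Then $\phi$ maps $\tilde U^\circ$ to $\mathbb C\setminus\{0,1\}$. The hyperbolic density of the target is bounded below on $|\phi|\le2$. The Schwarz lemma therefore bounds $|\nabla\log|\phi||$ at $z$ by an absolute constant. ∎

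Given $\ell\ge2$, set
$$E=e^{2C_0\ell},\qquad Q=2E^2,\qquad m=\min_{w\in\mathcal W}R_w .$$
The set $\mathcal W$ is nonempty because $L$ has negative vectors. The minimum is locally over a finite set, because $|w|^2\le\tau+2R_w$. So $m$ is a positive, locally Lipschitz function on $U^\circ$.

A minimum of harmonic functions is superharmonic. By (1), it follows that
$$\mu=\Omega-dd^c\log m$$
is a positive measure. By (10), $\log\max(m,\tau)$ is Lipschitz, so $k_s(\log m)\le0$ at each puncture of $U^\circ$. Lemma 1 gives
$$\mu(U^\circ)\ge h.\tag{11}$$

**Proposition 7.** *Suppose $\log(1/a)\ge C_r\ell$, with $C_r$ large enough. On every ball of radius $\ell$ in $U^\circ$ there is a function $u$ with $dd^cu=\mu$ and $|\nabla u|\le C_0$. Hence*
$$\int\chi\,d\mu\le C_0\int|\nabla\chi|\,dA\tag{12}$$
*for every Lipschitz function $\chi$ with compact support in such a ball.*

The ball need not be simply connected.

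*Proof.* For $w\in\mathcal W$, put $u_w=\log(R_w/m)\ge0$ on $\tilde U^\circ$. Then $dd^cu_w=\mu$ and $u_{\gamma w}(z)=u_w(\gamma^{-1}z)$. By Lemma 6, $|\nabla u_w|\le C_0$ wherever $u_w<\log(4E^4)$. Integrating along a geodesic gives
$$u_w(z')\le u_w(z)+C_0\operatorname{dist}(z,z')\quad\text{whenever the right side is less than }\log(4E^4).\tag{13}$$

Lift the centre of the ball to $z_0$. Let $\mathcal G$ be the set of deck transformations that move $z_0$ by at most $2\ell$. It suffices to find $v\in\mathcal W$ with
$$u_v(z_0)\le\log(4E),\qquad \gamma v=\pm v\ \text{ for all }\gamma\in\mathcal G.\tag{14}$$
Indeed, $u_v$ then descends to the ball, and (13) gives the gradient bound there.

All norms and values below are taken at $z_0$. Every $\gamma\in\mathcal G$ has $\|\gamma\|\le E$. Choose $w\in\mathcal W$ with $R_w=m$. If $\mathcal G$ fixes $w$, we are done. Otherwise choose $\gamma\in\mathcal G$ with
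$$v=\gamma w-w\ne0.$$
We show that this $v$ satisfies (14).

*Step 1: $m\le\tau$.* Let $M=L\cap(\gamma-1)V$, of rank $k\ge1$. Lemma 2 gives $\operatorname{covol}(M)^2\le(2E)^k$. Our hypothesis gives $2Ea<1$, so $k<r$. By (4) and Minkowski's theorem, $L^\vee\cap M^\perp$ contains a vector $w'\ne0$ with
$$|w'|^2\le r\,a\,(2Ea)^{k/(r-k)}\le r\,a\,(2Ea)^{1/r}\le\tau.$$
The last inequality holds when $C_r$ is large. Then $w'\in\mathcal W$ and $m\le R_{w'}\le\tau$.

*Step 2: $v$ is isotropic.* By Step 1, $|w|^2\le3\tau$, so $|v|^2\le12E^2\tau<1$. By stability $v\in L$. The integer $(v,v)$ is therefore zero, and $v\in\mathcal W$. By (13), $R_{\gamma w}\le Em$. Hence $R_v\le4Em$, which is the first condition in (14).

*Step 3: $\mathcal G$ preserves the line through $v$.* Suppose that $v'=\gamma'v$ is independent of $v$ for some $\gamma'\in\mathcal G$. By (13), $R_{v'}\le4E^2m$. Both vectors are isotropic, so
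$$|v|^2,\ |v'|^2\le8E^2m<1.$$
Thus $(v,v')=0$, and $v,v'$ span an isotropic plane $J$. In particular $r\ge4$. By (4),
$$\operatorname{covol}(L^\vee\cap J^\perp)\le8E^2m\,a^{r/2}.$$

The projection $J\to P_{z_0}$ is an isomorphism. So $J^\perp=J\oplus W$ with $W=J^\perp\cap P_{z_0}^\perp$, and this sum is orthogonal for the Hodge norm. For $j\in J$ and $y\in W$,
$$(j+y,j+y)=|y|^2,\qquad R_{j+y}=|j|^2/2.$$
By the definition of $m$, the convex body $\{|j|^2<2m,\ |y|^2\le\tau\}$ contains no nonzero point of $L^\vee$. Minkowski's theorem gives
$$m\,\tau^{(r-4)/2}\le C'_r\,E^2m\,a^{r/2},$$
where $C'_r$ depends only on $r$. Equivalently, $a^{-2}\le C'_rE^2(12Q^4)^{(r-4)/2}$. This is false when $C_r$ is large.

So each $\gamma'\in\mathcal G$ preserves the line through $v$. Being an automorphism of $L$, it sends $v$ to $\pm v$. This proves (14). Integration by parts gives (12). ∎

## 7. Cutting a curve of low gonality

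The next lemma is a continuous version of the recursive planar separator argument [LT]. The separating circle is chosen as in [HP]. In this section $C$ denotes absolute constants.

**Lemma 8.** *Let $\delta>0$ be smaller than a suitable absolute constant, and put $\ell=17d\,\delta^{-3}$. If a positive measure $\mu$ on $U^\circ$ satisfies (12) on all balls of radius $\ell$, then $\mu(U^\circ)\le C\delta\operatorname{area}(U^\circ)$.*

*Proof.* Write $\mathcal A=\operatorname{area}(U^\circ)$. For an open set $Z$ bounded by finitely many compact analytic arcs, write $|Z|$ for its area and $|\partial Z|$ for its boundary length.

Apply (12) to $\chi=(1-\operatorname{dist}(\cdot,Z)/\epsilon)_+$ and let $\epsilon\to0$. This gives
$$\mu(\bar Z)\le C|\partial Z|\qquad\text{if }\operatorname{diam}Z<\ell.\tag{15}$$
A maximal $\frac12$-separated set yields a Lipschitz partition of unity $\{\chi_i\}$, supported in unit balls, with $\sum|\nabla\chi_i|\le C$. Applying (12) to each $\chi\chi_i$ gives, with no condition on the diameter,
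$$\mu(\bar Z)\le C(|\partial Z|+|Z|).\tag{16}$$
For cusp neighbourhoods this follows by exhaustion.

*Removing the thin part.* Let $Z_0$ be the set where the injectivity radius exceeds $\delta$. By the collar lemma, its complement consists of at most $C\mathcal A$ cusps and collars. Each has area and boundary length at most $C\delta$. Hence $|\partial Z_0|\le C\delta\mathcal A$, and (16) gives $\mu(U^\circ\setminus Z_0)\le C\delta\mathcal A$.

*One cut.* Fix $f:B\to\mathbb P^1$ of degree $d$. Given $Z$, push its area measure forward to $\mathbb C$ by $f$. Choose $\rho$ such that some disc of radius $\rho$ has mass at least $|Z|/200$, while no disc of radius $\rho/2$ does. The concentric disc of radius $2\rho$ is covered by 64 discs of radius $\rho/2$, so it has mass at most $|Z|/3$.

Every concentric circle $T_t$ of radius $t\in[\rho,2\rho]$ therefore leaves mass at most $\frac{199}{200}|Z|$ on each side. By the coarea formula and Cauchy–Schwarz,
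$$\int_\rho^{2\rho}\operatorname{length}(Z\cap f^{-1}T_t)\,dt\le|Z|^{1/2}(4\pi\rho^2d)^{1/2}.$$
So we can cut $Z$ along some $f^{-1}T_t$, with a cut of length at most $4\sqrt{d|Z|}$. We choose $T_t$ to avoid the critical values of $f$ and the images of the punctures.

*Iteration.* Start with $Z_0$, and keep cutting every piece of area greater than $b=d/\delta^2$. The areas of the successive pieces containing a given point decrease geometrically. The total length of the cuts is therefore at most
$$\int_{Z_0}\ \sum_{Z\ni z,\ Z\text{ cut}}4\sqrt{d/|Z|}\ dA(z)\le C\sqrt{d/b}\,\mathcal A=C\delta\mathcal A .$$
Let $Z_1,\dots,Z_n$ be the connected components that remain. Then $|Z_i|\le b$ and $\sum_{i\ge1}|\partial Z_i|\le C\delta\mathcal A$. It suffices to prove $\mu(\bar Z_i)\le C|\partial Z_i|$ for each $i\ge1$.

*The pieces.* If $|\partial Z_i|\ge|Z_i|$, use (16). Otherwise $|Z_i|+|\partial Z_i|\le2b$, and we bound the diameter.

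We may assume the diameter exceeds $2\delta$. For $z\in Z_i$, every circle about $z$ of radius less than $\delta$ is embedded and meets $Z_i$. Each such circle either lies in $Z_i$ or meets $\partial Z_i$. So the $\delta$-ball about $z$ contains either area $\delta^2/2$ of $Z_i$ or length $\delta/2$ of $\partial Z_i$.

By connectedness there are at least $\operatorname{diam}(Z_i)/4\delta$ disjoint such balls. Hence $\operatorname{diam}Z_i\le16b/\delta<\ell$, and (15) applies. ∎

*Proof of Theorem B(1).* Take $\delta=c/d$, with $c=c(r)>0$ small, and put $\ell=17d\delta^{-3}=17c^{-3}d^4$. Suppose the hypothesis of Proposition 7 holds. Then (11), Lemma 8 and (9) give
$$h\le\mu(U^\circ)\le C\delta\operatorname{area}(U^\circ)\le C\,C_r\,c\,h.$$
Since $h>0$, this is false for small $c$. So the hypothesis fails, and $\log\Delta=r\log(1/a)\le C(r)d^4$. ∎

## 8. Applications

**Lemma 9.** *In the situation of Theorem B, let $\alpha\in L_{\mathbb Q}$ satisfy $(\gamma-1)\alpha\in L^\vee$ for every monodromy element $\gamma$. Then $n\alpha\in L$ for some $1\le n\le\exp(2C(r)d^4)$.*

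*Proof.* Put $\beta=\Delta\alpha$, so that $(\gamma-1)\beta\in L$. Let $q$ be the order of $\beta$ modulo $L^\vee$. The lattice $L'=\{v\in L:(v,\beta)\in\mathbb Z\}$ is invariant. Its dual is $L^\vee+\mathbb Z\beta$ and its discriminant is $q^2\Delta$.

For $y\in L^\vee$, the vector $(\gamma-1)y$ lies in $L$, and
$$((\gamma-1)y,\beta)=(y,(\gamma^{-1}-1)\beta)\in\mathbb Z.$$
For $u=(\gamma-1)\beta\in L$ we have $(u,\beta)=-(u,u)/2\in\mathbb Z$. So the $L'$-variation is stable, and it is clearly generic. Theorem B gives $q^2\Delta\le\exp(C(r)d^4)$. Take $n=q\Delta^2$. ∎

*Proof of Theorem A.* Spread $X$ out over an open set $U\subset B$. Let $H$ be the second integral cohomology of a fibre, with its intersection form or Beauville–Bogomolov form. Double the form if necessary to make it even. The lattice $\mathrm{NS}=\mathrm{NS}(\bar X)$ consists of the classes that are Hodge everywhere on $\tilde U$.

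After a cover of degree bounded in terms of $H$, the monodromy is trivial on $H/3H$ and on $H^\vee/H$. Its action on $\mathrm{NS}$ is finite, since it fixes an ample class whose complement is definite. That action is therefore trivial.

Let $T=\mathrm{NS}^\perp$. Since $H^\vee$ projects onto $T^\vee$, the monodromy is trivial on $T^\vee/T$. By local Torelli the period map is nonconstant. So we have a generic stable variation for $L=T(-1)$, and Theorem B bounds $|\operatorname{disc}T|$.

The first bound follows, because $|\operatorname{disc}\mathrm{NS}|\le|\operatorname{disc}H|\,|\operatorname{disc}T|$. There are only finitely many integral lattices of bounded rank and discriminant.

By the Kummer sequence, the divisible part of $\mathrm{Br}(\bar X)$ is $(H/\mathrm{NS})\otimes\mathbb Q/\mathbb Z$, compatibly with monodromy. For K3 and abelian surfaces this is the whole group. Orthogonal projection gives $T\subset H/\mathrm{NS}\subset T^\vee$. So Lemma 9 bounds the order of every invariant element. The group has corank $r$, and the second bound follows.

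Finally let $X$ be a K3 surface. Tsen's theorem gives $\mathrm{Br}(K)=0$, so the kernel of $\mathrm{Br}(X)\to\mathrm{Br}(\bar X)$ embeds in $H^1(K,\mathrm{Pic}\,\bar X)$. The Galois group acts on $\mathrm{Pic}\,\bar X$, a free abelian group of rank at most 20, through a group of bounded order. So this kernel has bounded order. ∎

*Proof of Corollary C.* By Theorem A, $\mathrm{NS}(\bar A)$ lies in a finite list. On an abelian surface, a class of positive square is ample up to sign. So there are an ample class $\theta$ and a basis $n_i$ of $\mathrm{NS}(\bar A)$ with bounded intersection numbers.

The endomorphisms $x_i=\deg(\phi_\theta)\,\phi_\theta^{-1}\phi_{n_i}$ span the Rosati-symmetric part of $\mathrm{End}(\bar A)_{\mathbb Q}$. Their characteristic polynomials are determined by those intersection numbers, so their Rosati norms are bounded.

CM factors are isotrivial. So $\mathrm{End}(\bar A)_{\mathbb Q}$ is $\mathbb Q$, $\mathbb Q^2$, a real quadratic field, or an indefinite quaternion algebra, possibly split. In each case the products $x_ix_j$ span it.

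The Rosati norm is submultiplicative, and the Rosati form has bounded denominators on $\mathrm{End}(\bar A)$. Hence $\mathrm{End}(\bar A)$ has a $\mathbb Z$-basis whose Gram matrix lies in a finite set. Its structure constants in this basis are bounded integers. ∎

*Proof of Corollary D.* We may assume $\Delta>2^r$. At a very general point of the curve, no nonzero vector of $L$ is Hodge. Suppose that $1\ne\gamma\in\Gamma$ fixes a lift of this point. Then $\gamma$ has finite order, and the two cases in the proof of Proposition 4 force $(\gamma-1)V=V$. Lemma 2 then gives $\Delta\le2^r$, a contradiction.

So $\Gamma$ acts freely over a dense Zariski open subset of the curve. The smooth part of that subset carries a generic stable $L$-variation, and Theorem B applies. ∎
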